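# A $(\mathbb Z/2)^\infty$ summand of topologically slice knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Hedden, Kim and Livingston that the smooth concordance group of topologically slice knots has a direct summand isomorphic to $(\mathbb Z/2)^\infty$. The summand is explicit. It splits off the full concordance group, and it remains a summand modulo knots of Alexander polynomial one. The main tool is a unique factorization theorem for linking forms equipped with a real-valued function. A $p$-adic version of that theorem proves the Livingston–Naik conjecture that every knot of algebraic order four has infinite concordance order.

## 1. Introduction

Let $\mathcal C$ be the smooth knot concordance group and $\mathcal T$ the subgroup of topologically slice knots. Let $\mathcal C_\Delta\subset\mathcal T$ be generated by the knots of Alexander polynomial one.

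**Previous results.** Hedden, Kim and Livingston [HKL] proved that $\mathcal T$ contains a subgroup $(\mathbb Z/2)^\infty$ that injects into $\mathcal T/\mathcal C_\Delta$. They conjectured that $\mathcal T$ has a *summand* of this form. Chen [Ch] found such a subgroup in the quotient $\mathcal T_0/\mathcal T_1$ of the bipolar filtration. A subgroup $\mathbb Z^\infty\subset\mathcal T/\mathcal C_\Delta$ was found in [HLR]. Summands $\mathbb Z^\infty\subset \mathcal T$ were constructed in [Ho, OSS, DHST], using homomorphisms that vanish on torsion. To my knowledge, not even one $\mathbb Z/2$ summand of $\mathcal T$ was known.

**New results.** Let $K_{n,m}(J)$ be the boundary of the plumbing of two annuli whose cores are tied in $J$ and $-J$, with framings $n$ and $-m$. Thus $K_{n,n}(J)$ is the knot $K_{J,n}$ of [HKL]. Let $U$ be the unknot.

**Theorem A.** *Let $J$ be a topologically slice knot of genus $g$ with $\tau(J)>0$. Put*
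$$T_{n,m}=K_{n,m}(U)\,\#-K_{n,m}(J),\qquad \mathcal I=\{(n,m): n\ge m\ge 4g+3,\ 4nm+1\text{ is not a square}\}.$$
*The knots $T_{n,m}$ are topologically slice, and*
$$\mathcal C=\mathcal C'\oplus\bigoplus_{(n,m)\in\mathcal I}\langle T_{n,m}\rangle$$
*for a subgroup $\mathcal C'$ containing all knots of determinant one. For $(n,m)\in\mathcal I$, the knot $T_{n,m}$ has order two if $n=m$ and infinite order if $n>m$.*

*In particular, both $\mathcal T$ and $\mathcal T/\mathcal C_\Delta$ have a direct summand isomorphic to $(\mathbb Z/2)^\infty\oplus\mathbb Z^\infty$.*

The set $\mathcal I$ contains $(m,m)$ and $(m+2,m)$ for every $m\ge4g+3$. One can take $J$ to be the untwisted positive Whitehead double of the right-handed trefoil, which is topologically slice [FQ] and has $g=\tau=1$ [He]. Then the knots $T_{n,n}$ with $n\ge7$ form a basis of a $(\mathbb Z/2)^\infty$ summand. Unlike in [HKL], no arithmetic condition on $n$ is needed. The proof is independent of the Floer computations in [HKL].

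The method also restricts torsion of other orders. Livingston and Naik conjectured that knots of order four in Levine's algebraic concordance group have infinite concordance order [LN2, Conjecture 1.4]. They proved this when, for some prime $p\equiv3\pmod 4$, the $p$-torsion in the first homology of the double branched cover is cyclic of order an odd power of $p$ [LN1, LN2]. A further partial result is in [LN3].

**Theorem B.** *Every knot of algebraic order four has infinite order in the topological concordance group, and hence in $\mathcal C$. In particular, Levine's homomorphism onto the algebraic concordance group does not split in either category.*

**Method.** Correction terms and Casson–Gordon signatures of a slice knot vanish on *some* metabolizer. Section 2 turns obstructions of this kind into homomorphisms to $\mathbb Z$ and $\mathbb Z/2$. It is modelled on Witt's theory of quadratic forms, and Lemma 2.3 adapts Harrison's uniqueness argument for forms of higher degree [Ha]. Section 3 proves Theorem A, and Section 4 proves Theorem B.

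## 2. Decorated forms

We work in one of two settings. Only the first is needed for Theorem A.

**(F)** A *module* is a finite abelian group $G$. A *form* is a nonsingular symmetric pairing $\lambda\colon G\times G\to\mathbb Q/\mathbb Z$. A *decoration* is a function $f\colon G\to\mathbb R$ with $f(0)=0$.

**(P)** Fix a prime $p$ and an irreducible symmetric polynomial $\delta\in\mathbb Q_p[t]$. A *module* is a finite-dimensional $\mathbb Q_p[t^{\pm1}]$-module $G$ killed by a power of $\delta$. A *form* is a nonsingular, skew-symmetric, $t$-invariant bilinear form $\lambda\colon G\times G\to\mathbb Q_p$. A *decoration* is the germ at $0$ of a function $f$ from an open subgroup of $G$ to $\mathbb R^{\mathbb N}$, such that $f(0)=0$ and each coordinate of $f$ is bounded.

In setting (P), every identity involving a decoration is an identity of germs: it is asserted when all variables lie in a sufficiently small open subgroup. Linear maps are continuous and linear surjections are open. So we may substitute linear expressions into such identities, and we may lift small elements to small elements along surjections. With this convention, the proofs below apply to both settings.

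Modules have finite length. A submodule $A\subset G$ satisfies $A^{\perp\perp}=A$ and $\operatorname{len}A+\operatorname{len}A^\perp=\operatorname{len}G$.

Put $\nabla_af(x)=f(x+a)-f(x)$. These operators commute, and for $k\ge1$,
$$\nabla_a^kf=0\quad\Longrightarrow\quad\nabla_af=0.\tag{2.1}$$
Indeed, if $\nabla_a^kf=0$, each coordinate of $i\mapsto f(x+ia)$ is a bounded polynomial on $\mathbb Z$, hence constant.

### 2.1. The Witt group

A *decorated form* is a triple $X=(G,\lambda,f)$. Isomorphisms are module isomorphisms preserving $\lambda$ and $f$. Put $-X=(G,-\lambda,-f)$. The sum $X_1\oplus X_2$ is the orthogonal sum with decoration $f_1(x_1)+f_2(x_2)$. Thus a *summand* of $X$ is a submodule $A$ such that $G=A\oplus A^\perp$ and $f(a+b)=f(a)+f(b)$ for $a\in A$, $b\in A^\perp$.

A *Lagrangian* is a submodule $L$ with $L=L^\perp$. We call $X$ *metabolic* if $f$ vanishes on some Lagrangian. We write $X\sim Y$ if $X\oplus-Y$ is metabolic.

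A submodule $I\subset I^\perp$ is *reducing* if $f(x+a)=f(x)$ for all $x\in I^\perp$ and $a\in I$. In that case $I^\perp/I$ inherits a decorated form $X_I$, called a *reduction* of $X$. We call $X$ *reduced* if $0$ is its only reducing submodule. Summands of reduced forms are reduced.

**Lemma 2.1.** *The relation $\sim$ is an equivalence relation, and its classes form an abelian group $\mathcal W$ under $\oplus$. Moreover $X\sim X_I$ for every reducing $I$. So successive reductions lead from $X$ to a reduced representative of its class.*

*Proof.* If $L$ is a Lagrangian and $I$ is reducing, then
$$((L\cap I^\perp)+I)^\perp=(L+I)\cap I^\perp=(L\cap I^\perp)+I.$$
So the image of $L\cap I^\perp$ is a Lagrangian of $X_I$. Hence reductions of metabolic forms are metabolic.

In $X\oplus-Y\oplus Y\oplus-Z$, the diagonal of the middle two terms is reducing, with reduction $X\oplus-Z$. This proves transitivity. Reflexivity and inverses come from the diagonal of $X\oplus-X$. Symmetry and compatibility with sums are clear.

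Finally, $\{(x,[x]):x\in I^\perp\}$ is a Lagrangian of $X\oplus-X_I$ on which the decoration vanishes. ∎

**Lemma 2.2.** *Let $X_1,X_2$ be reduced, and let $I$ be a reducing submodule of $X_1\oplus X_2$. Then $I$ is the graph of an isomorphism from a summand of $X_1$ to a summand of $-X_2$. Moreover, equivalent reduced forms are isomorphic.*

*Proof.* Let $I_1=I\cap G_1$. The annihilator in $G_1$ of the projection of $I^\perp$ is $I_1$, so this projection equals $I_1^\perp$. Given $x\in I_1^\perp$ and $a\in I_1$, choose $(x,y)\in I^\perp$. Translating by $(a,0)\in I$ gives $f_1(x+a)=f_1(x)$. Thus $I_1$ is reducing, and so $I_1=0$. Likewise $I\cap G_2=0$.

Therefore $I$ is the graph of a module isomorphism $\theta\colon A_1\to A_2$ between submodules $A_i\subset G_i$. Also, $I^\perp$ projects onto each $G_i$.

Let $x\in G_1$, $a\in A_1$ and $b\in A_1^\perp$. Choose $(x,y)\in I^\perp$. Then $(x+b,y)\in I^\perp$ too, so
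$$\nabla_af_1(x)=-\nabla_{\theta a}f_2(y)=\nabla_af_1(x+b).$$
Hence
$$\nabla_a\nabla_bf_1=0\qquad(a\in A_1,\ b\in A_1^\perp).\tag{2.2}$$
For $a\in A_1\cap A_1^\perp$, equations (2.2) and (2.1) give $\nabla_af_1=0$. So $A_1\cap A_1^\perp$ is reducing, hence zero, and $G_1=A_1\oplus A_1^\perp$. Evaluating (2.2) at $0$ shows that $A_1$ is a summand. The same holds for $A_2$. Both the form and the decoration vanish on $I$, so $\theta$ reverses their signs.

For the last claim, let $I$ be a Lagrangian on which the decoration vanishes. It is reducing, and $I=I^\perp$ projects onto both factors. So $X_1\cong-X_2$. ∎

### 2.2. Unique factorization

Let $P(X)$ be the largest submodule $P$ such that $\nabla_af=0$ for all $a\in P$. Then
$$P(X_1\oplus X_2)=P(X_1)\oplus P(X_2).\tag{2.3}$$
Indeed, the identity $\nabla_af_1(x)+\nabla_bf_2(y)=0$ gives $\nabla_a^2f_1=0$ and $\nabla_b^2f_2=0$, and (2.1) applies.

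**Lemma 2.3.** *If $P(X)=0$, then $X$ has a unique decomposition into nonzero indecomposable summands, up to order.*

*Proof.* Existence follows by induction on length.

Let $\pi$ be the orthogonal projection onto a summand, and put $\bar\pi=1-\pi$. From $f=f\circ\pi+f\circ\bar\pi$ we get
$$\nabla_{\pi u}\nabla_vf=(\nabla_{\pi u}\nabla_{\pi v}f)\circ\pi=\nabla_u\nabla_{\pi v}f.$$
So in $D(u,v,w)=\nabla_u\nabla_v\nabla_wf$, the projection onto any summand can be moved from one argument to another. If $\pi'$ is a second such projection, then
$$D(\bar\pi\pi'\pi u,v,w)=D(\pi u,\bar\pi v,\pi'w)=D(u,\pi\bar\pi v,\pi'w)=0.$$
Take $v=w=\bar\pi\pi'\pi u$. By (2.1), the image of $\bar\pi\pi'\pi$ lies in $P(X)=0$. Likewise $\pi\pi'\bar\pi=0$. Hence $\pi\pi'=\pi\pi'\pi=\pi'\pi$.

Now let $(\pi_i)$ and $(\pi'_j)$ be the projections of two decompositions into indecomposables. Since they commute, $\pi_iG=\bigoplus_j\pi_i\pi_j'G$ is a decomposition of decorated forms. So each $\pi_iG$ lies in some $\pi'_jG$. By symmetry, the two decompositions agree. ∎

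An *atom* is a nonzero, reduced, indecomposable decorated form $E$ with $P(E)=0$.

Let $X$ be reduced and put $P=P(X)$. Then $P\cap P^\perp$ is reducing, hence zero. So $X=(P,\lambda,0)\oplus X^\circ$, where $X^\circ$ is the restriction to $P^\perp$ and $P(X^\circ)=0$. By Lemma 2.3, $X^\circ$ is uniquely a sum of atoms, which we call the *atoms of $X$*. Let $m_E(X)$ be the number of them isomorphic to $E$. By (2.3), $m_E(X_1\oplus X_2)=m_E(X_1)+m_E(X_2)$ whenever $X_1\oplus X_2$ is reduced.

**Theorem 2.4.** *(a) For each atom $E$, the following formula, applied to reduced representatives $X$, defines a homomorphism on $\mathcal W$:*
$$\phi_E[X]=\begin{cases}m_E(X)\bmod 2\ \in\mathbb Z/2&\text{if }E\cong-E,\\ m_E(X)-m_{-E}(X)\ \in\mathbb Z&\text{if }E\not\cong-E.\end{cases}$$

*(b) If $X$ is reduced and $[X]$ has finite order, then each atom $E$ of $X$ satisfies $E\cong -E$ and $m_E(X)=1$.*

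*Proof.* (a) The map is well defined by Lemma 2.2. We prove additivity for reduced $X_1,X_2$ by induction on their total length. It is clear if $X_1\oplus X_2$ is reduced.

Otherwise Lemma 2.2 gives $X_1\cong Z\oplus X_1'$ and $X_2\cong-Z\oplus X_2'$ with $Z\ne0$. Since $\phi_E[Z]+\phi_E[-Z]=0$, induction gives
$$\phi_E[X_1]+\phi_E[X_2]=\phi_E[X_1']+\phi_E[X_2']=\phi_E[X_1'\oplus X_2']=\phi_E[X_1\oplus X_2].$$

(b) A reduced form has no summand $E\oplus-E$. So an atom $E\not\cong-E$ of $X$ would give $\phi_E[X]=m_E(X)>0$ in $\mathbb Z$, which is impossible. For the same reason an atom $E\cong-E$ cannot occur twice. ∎

In setting (F), write $|X|$ for the order of $G$, and put $\operatorname{osc}X=\max f-\min f$. Passing to a reduction or a summand replaces $G$ by a subquotient and introduces no new values of $f$. So for every decorated form $X$,
$$\phi_E[X]\ne0\quad\Longrightarrow\quad |E|\text{ divides }|X|\ \text{ and }\ \operatorname{osc}E\le\operatorname{osc}X.\tag{2.4}$$

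## 3. Proof of Theorem A

### 3.1. Concordance homomorphisms

We use setting (F). Let $Y$ be a $\mathbb Z/2$-homology sphere with linking form $\lambda$ and spin structure $\mathfrak s_0$. Using the correction terms of [OS], define
$$X(Y)=(H_1(Y),\lambda,f),\qquad f(x)=d(Y,\mathfrak s_0+PD(x))-d(Y,\mathfrak s_0).$$
Then $X(Y\#Y')\cong X(Y)\oplus X(Y')$ and $X(-Y)\cong-X(Y)$.

If $K$ is smoothly slice, its double branched cover $\Sigma(K)$ bounds a smooth $\mathbb Z/2$-homology ball $W$. The kernel of $H_1(\Sigma(K))\to H_1(W)$ is a Lagrangian [CG], and it is Poincaré dual to the image of $H^2(W)$. Since $W$ is spin, the corresponding spin$^c$ structures extend over $W$, so their correction terms vanish [OS]. Thus $X(\Sigma(K))$ is metabolic, and
$$\Phi\colon\mathcal C\to\mathcal W,\qquad\Phi(K)=[X(\Sigma(K))]$$
is a homomorphism. Each atom $E$ now gives a concordance homomorphism $\phi_E\circ\Phi$.

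For the rest of this section put
$$N=2n,\qquad M=2m,\qquad q=NM+1,\qquad \hat J=J\#J^r,\qquad Y_{n,m}(J)=\Sigma(K_{n,m}(J)),$$
where $J^r$ is the reverse of $J$. By [AK] (see also [HKL, §2]), $Y_{n,m}(J)$ is surgery on a Hopf link with local knots $\hat J$ and $-\hat J$ tied in its components, and with respective framings $N$ and $-M$. In particular,
$$-Y_{n,m}(J)\cong Y_{m,n}(J),\qquad Y_{n,m}(U)=S^3_{q/M}(U).\tag{3.1}$$

### 3.2. Lens spaces give atoms

**Lemma 3.1.** *Let $n,m\ge1$, and suppose that $q$ is not a square. Then $E_{n,m}=X(Y_{n,m}(U))$ is an atom of order $q$, and its decoration satisfies*
$$\max f=\frac N4\Big(1-\frac1q\Big),\qquad\min f=-\frac M4\Big(1-\frac1q\Big).$$

*Proof.* Use the standard affine labelling of spin$^c$ structures by $i\in\mathbb Z/q$. The spin structure has label $i_0=(q+M-1)/2$. Since $q\equiv1\pmod M$, the recursion of [OS, Proposition 4.8] gives
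$$d(S^3_{q/M}(U),i)=\frac{(2i+1-q-M)^2}{4qM}-\frac{(2j-M)^2}{4M}\qquad(0\le i<q+M),$$
where $j\in[0,M)$ is the residue of $i$ modulo $M$.

Put $x=i-i_0$, and let $\|x\|$ be the distance from $x$ to $M\mathbb Z$. Since $i_0\equiv M/2\pmod M$, we obtain
$$f(x)=\frac1M\Big(\frac{x^2}q-\|x\|^2\Big)\qquad(|x|\le NM/2).$$
The maximum has the stated value and is attained only at $\pm x_0$, where $x_0=NM/2$. Since $\|x\|\le\min(|x|,M/2)$, the minimum is attained at $x=M/2$ and has the stated value.

As $q$ is not a square, $f$ vanishes only at $0$. A decoration vanishes on every reducing subgroup and on $P$. So $E_{n,m}$ is reduced and $P(E_{n,m})=0$.

Suppose that $E_{n,m}=A\oplus B$, and write $x_0=a+b$. Since $f$ is even, $f(a-b)=f(a)+f(b)=f(x_0)$. So $a-b=\pm(a+b)$. As $q$ is odd, $a=0$ or $b=0$. But $x_0$ generates $\mathbb Z/q$, so $A=0$ or $B=0$. ∎

The order, maximum and minimum determine $(n,m)$. Together with (3.1), this shows that the atoms $E_{n,m}$ with $(n,m)\in\mathcal I$ are pairwise nonisomorphic even up to sign. It also shows that $E_{n,m}\cong-E_{n,m}$ exactly when $n=m$.

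### 3.3. Tying in $J$ decreases the oscillation

**Lemma 3.2.** *Let $J$ have genus $g$ and $\tau(J)>0$. If $n,m\ge4g+3$, then*
$$\operatorname{osc}X(Y_{n,m}(J))<\frac{N+M}4-1.$$

*Proof.* Put $Y=Y_{n,m}(J)$. Write $d_{\max}$ and $d_{\min}$ for the largest and smallest correction terms of a manifold. By (3.1) and the symmetry of the hypotheses, it suffices to prove $d_{\max}(Y)<N/4-1/2$.

*Step 1: a cobordism.* Let
$$Y'=S^3_{N+1}(\hat J)\,\#-S^3_{M-1}(\hat J),\qquad q'=(N+1)(M-1).$$
This is surgery on the split link $\hat J\sqcup-\hat J$ with framings $N+1$ and $-M+1$. Blow up along a $(-1)$-framed unknot encircling one strand of each component. The result is the surgery diagram of $Y$ with one extra curve, and its linking matrix is
$$\begin{pmatrix}N&1&1\\1&-M&-1\\1&-1&-1\end{pmatrix}.$$
Let $Z$ be the trace of the first two surgeries. Let $W$ be the cobordism from $Y$ to $Y'$ given by the third handle.

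The space $H_2(W;\mathbb Q)$ is spanned by the projection $h$ of the third basis vector to the orthogonal complement of the first two. The matrix has determinant $q'$, and its upper left $2\times2$ block has determinant $-q$. So $h^2=-q'/q$, and $W$ is negative definite.

Any spin$^c$ structure $\mathfrak s$ on $Y$ extends over $Z$. It then extends to a structure $\mathfrak t$ on $Z\cup W$ whose Chern class takes any prescribed odd value on the third basis vector. Choose this value so that $|\langle c_1(\mathfrak t),h\rangle|\le1$. Then $c_1(\mathfrak t|_W)^2\ge-q/q'$.

Applied to $W$ with an arc drilled out, [OS, Theorem 9.6] gives
$$c_1(\mathfrak t|_W)^2+1\le4d(Y',\mathfrak t|_{Y'})-4d(Y,\mathfrak s).$$
Since $q-q'=N-M+2<N+1$, we conclude that
$$d_{\max}(Y)\le d_{\max}(S^3_{N+1}(\hat J))-d_{\min}(S^3_{M-1}(\hat J))+\frac1{4(M-1)}.\tag{3.2}$$

*Step 2: integer surgeries.* By [NW, Proposition 1.6], the correction terms of $S^3_r(\hat J)$, for an integer $r>0$, are the numbers
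$$\frac{(r-2i)^2}{4r}-\frac14-2V_i\qquad(0\le i\le r/2),$$
where the $V_i=V_i(\hat J)$ are nonnegative integers. Since $\tau(\hat J)>0$, we have $V_0\ge1$ [HW]. Since $\hat J$ has genus $2g$, [Ra, Theorem 2.3] gives $V_i=0$ for $i\ge2g$ and $2V_i\le2g-i+1$ for $0\le i<2g$.

Take $r=N+1$. The term with $i=0$ is at most $N/4-2$. The other terms are at most $(r-2)^2/(4r)-1/4$. Hence
$$d_{\max}(S^3_{N+1}(\hat J))\le\frac N4-1+\frac1{N+1}.$$

Now take $r=M-1\ge8g+5$. For $i<2g$,
$$\frac{(r-2i)^2}{4r}-2V_i\ge\frac r4-i-(2g-i+1)>0.$$
For $i\ge 2g$ the left side is also nonnegative. Hence $d_{\min}(S^3_{M-1}(\hat J))\ge-1/4$.

Substituting in (3.2) and using $N,M\ge14$ gives
$$d_{\max}(Y)\le\frac N4-\frac34+\frac1{N+1}+\frac1{4(M-1)}<\frac N4-\frac12.\qquad∎$$

### 3.4. The splitting

The knot $K_{n,m}(J)$ is obtained from $K_{n,m}(U)$ by satellite operations with the topologically slice companions $J$ and $-J$. So $T_{n,m}$ is topologically slice. The knots $K_{n,n}(J)$ and $K_{n,n}(U)$ are negative amphichiral [HKL, Proposition 1.1], so $2T_{n,n}=0$ in $\mathcal C$.

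Let $\mathcal A$ be the direct sum of cyclic groups with generators $e_\kappa$, for $\kappa=(n,m)\in\mathcal I$. Here $e_\kappa$ has order two if $n=m$ and infinite order otherwise. Define homomorphisms
$$\iota\colon\mathcal A\to\mathcal C,\quad\iota(e_\kappa)=T_\kappa,\qquad\qquad\psi\colon\mathcal C\to\mathcal A,\quad\psi(K)=\sum_{\kappa\in\mathcal I}\phi_{E_\kappa}(\Phi(K))\,e_\kappa.$$
The sum is finite by (2.4). Also by (2.4), $\psi$ vanishes on knots of determinant one.

Lemma 3.1 gives $\psi(K_\kappa(U))=e_\kappa$. So $\psi\iota=1-\nu$, where the endomorphism $\nu$ satisfies $\nu(e_\kappa)=\psi(K_\kappa(J))$. By Lemmas 3.1 and 3.2,
$$\operatorname{osc}X(Y_\kappa(J))<\frac{N+M}4-1<\operatorname{osc}E_\kappa.$$
By (2.4), $\nu(e_\kappa)$ is therefore a combination of generators $e_{\kappa'}$ with $\operatorname{osc}E_{\kappa'}<\operatorname{osc}E_\kappa$.

Only finitely many $E_{\kappa'}$ have oscillation below a given bound. So each element of $\mathcal A$ is killed by a power of $\nu$. Thus $\psi\iota$ is an automorphism, with inverse $\sum_{i\ge0}\nu^i$.

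It follows that $\iota$ is injective and $\mathcal C=\ker\psi\oplus\iota(\mathcal A)$. Since $\iota(\mathcal A)\subset\mathcal T$ and $\mathcal C_\Delta\subset\ker\psi$, the group $\mathcal A$ also splits off $\mathcal T$ and $\mathcal T/\mathcal C_\Delta$. This proves Theorem A. ∎

**Remark 3.3.** The subgroups of $\mathcal C$ constructed in [HKL] and [Ch] are themselves summands. They are generated by knots $K_i$ of order two with pairwise coprime determinants, and the obstruction verified in those papers says that $\Phi(K_i)\neq0$.

Correction terms satisfy $f(x)\equiv\pm\lambda(x,x)\pmod{\mathbb Z}$, and the groups have odd order. So in a reduced representative of $\Phi(K_i)$, the subgroup $P$ is isotropic, hence zero. Choose an atom $E_i$ of this representative. By Theorem 2.4(b) and (2.4), $\phi_{E_i}(\Phi(K_j))\in\mathbb Z/2$ is $1$ if $i=j$ and $0$ otherwise. These homomorphisms give a retraction.

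## 4. Proof of Theorem B

Let $K$ have algebraic order four. By Levine's criterion [Le, Proposition 22], there are a prime $p$ and a monic irreducible symmetric factor $\delta$ of $\Delta_K$ over $\mathbb Q_p$ with the following properties. It has odd multiplicity in $\Delta_K$, it has even degree $2k$, and the Hilbert symbol satisfies
$$\big((-1)^k\delta(1)\delta(-1),\,-1\big)_p=-1.\tag{4.1}$$
We use setting (P) for this $p$ and $\delta$.

**Lemma 4.1.** *No form $\lambda$ on a module of odd length $e$ is isomorphic to $-\lambda$.*

*Proof.* The symmetric form $b(u,v)=\lambda(u,(t-t^{-1})v)$ has rank $2ke$. Modulo squares, its determinant is $\det(t-t^{-1})=(\delta(1)\delta(-1))^e$. The Hasse invariants of $b$ and $-b$ differ by $((-1)^{ke}\det b,-1)_p$, which is $-1$ by (4.1). ∎

No root of $\delta$ is a root of unity. Otherwise a cyclotomic polynomial would have odd multiplicity in $\Delta_K$. The Levine–Tristram signature function would then jump, and $K$ would have infinite algebraic order.

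The roots of $\delta$ have equal $p$-adic absolute values and product $1$, so they are units. Choose $n_0\ge1$ with $|\xi^{n_0}-1|_p<1$ for every root $\xi$, and put $n_j=n_0p^j$. On every module we then have the operator
$$\ell=\log(t^{n_0})=\lim_{j\to\infty}p^{-j}(t^{n_j}-1).\tag{4.2}$$
It commutes with module maps and is skew-adjoint for every form. It is invertible, because no $\xi$ is a root of unity.

### 4.1. A decoration from signatures

We decorate the Milnor pairing of $K$ by Casson–Gordon type signatures of all the $n_j$-fold cyclic covers at once. As in [Fr], we express these signatures as rho invariants.

Call a compact connected manifold $Z$ *admissible* if:

- $H_1(Z)\cong\mathbb Z$, with a chosen generating loop $\mu$;
- the infinite cyclic cover $Z_\infty$ has finite-dimensional homology over every field.

Zero surgeries on knots and exteriors of locally flat slice disks are admissible [Mi], with $\mu$ a meridian.

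Let $Z_n$ be the $n$-fold cyclic cover and $\mu_n$ the preimage of $\mu$. Then
$$H_1(Z_n)=H_1(Z_\infty)/(t^n-1)\ \oplus\ \mathbb Z\mu_n.$$
Let $\epsilon\colon H_1(Z_n)\to\mathbb Z$ be the second projection. Let $V(Z)$ be the $\delta$-primary part of $H^1(Z_\infty;\mathbb Q_p)$.

The classes in $V(Z)$ that take values in $\mathbb Z_p$ form an open subgroup $\Lambda$. This holds because $H_1(Z_\infty)$ is finitely generated over $\mathbb Z[t^{\pm1}]$ and the operators $t^i$, $i\in\mathbb Z$, are uniformly bounded on $V(Z)$. By (4.2), there is a compact open subgroup of $V(Z)$ whose elements $v$ satisfy
$$p^{-j}(t^{n_j}-1)v\in\Lambda\quad\text{for all }j\ge0.$$
For such $v$, the class $p^{-j}v$ modulo $\mathbb Z_p$ defines a character
$$\chi_{j,v}\colon H_1(Z_{n_j})\to\mathbb Q_p/\mathbb Z_p\subset\mathbb Q/\mathbb Z,\qquad\chi_{j,v}(\mu_{n_j})=0.$$
It has finite $p$-power order. Fix a transcendental $z\in U(1)$, and put $\alpha_{j,v}=e^{2\pi i\chi_{j,v}}z^\epsilon$.

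The next lemma is the usual Casson–Gordon argument [CG].

**Lemma 4.2.** *The homology of $Z_{n_j}$ with coefficients in $\mathbb C$ twisted by $\alpha_{j,v}$ vanishes.*

*Proof.* Replace $Z$ by a homotopy equivalent finite complex. The twisted chain complex is defined over $\mathbb Z[\zeta][z^{\pm1}]$, where $\zeta$ is a $p$-power root of unity. Its reduction modulo $(p,1-\zeta)$ is $C_*(Z_\infty;\mathbb F_p)$, which becomes acyclic over $\mathbb F_p(z)$ by admissibility. Ranks of boundary maps cannot increase under reduction. So the original complex is acyclic over $\mathbb Q(\zeta)(z)\subset\mathbb C$. ∎

Let $\rho(Q,\alpha)\in\mathbb R$ be the Atiyah–Patodi–Singer invariant of a closed oriented 3-manifold $Q$ with a character $\alpha\colon H_1(Q)\to U(1)$. If $(Q,\alpha)=\partial(W,\alpha)$, then by [APS],
$$\rho(Q,\alpha)=\operatorname{sign}W-\operatorname{sign}_\alpha W.\tag{4.3}$$
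By Novikov additivity, this also holds for topological $W$. Indeed, over any group, smooth and topological oriented bordism agree in dimension three, and topological bordism in dimension four is generated by smooth manifolds and the simply connected $E_8$-manifold.

Let $Y=S^3_0(K)$, and let $F\subset Y_\infty$ be a lift of a capped-off Seifert surface. Milnor's pairing $\lambda(u,v)=\langle u\cup v,[F]\rangle$ on $H^1(Y_\infty;\mathbb Q_p)$ is nonsingular, skew-symmetric and $t$-invariant [Mi]. Since $\delta$ is symmetric, $V(Y)$ is an orthogonal summand. Its length is the multiplicity of $\delta$ in $\Delta_K$, which is odd. Define
$$X_K=(V(Y),\lambda,f),\qquad f(v)_j=\rho(Y_{n_j},\alpha_{j,v})-\rho(Y_{n_j},\alpha_{j,0}).$$
The $j$-th coordinate is constant on cosets of $p^j\Lambda$, so it is bounded on the compact domain of $f$. Thus $X_K$ is a decorated form.

**Lemma 4.3.** *If $r\ge1$ and $rK$ is topologically slice, then $X_K^{\oplus r}$ is metabolic.*

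*Proof.* There is a standard cobordism from $r$ disjoint copies of $Y$ to $S^3_0(rK)$, obtained by gluing copies of $Y\times[0,1]$ along neighbourhoods of meridians. It is homotopy equivalent to $r$ copies of $Y$ with their meridians identified. Cap it off with the exterior of a slice disk.

The resulting 4-manifold $W$ has boundary $r$ copies of $Y$, and it is admissible by Mayer–Vietoris. All the boundary meridians are freely homotopic in $W$.

By Milnor's duality theorem [Mi], $(W_\infty,\partial W_\infty)$ satisfies three-dimensional Poincaré–Lefschetz duality over $\mathbb Q_p$. So the image of $H^1(W_\infty;\mathbb Q_p)$ in $H^1(\partial W_\infty;\mathbb Q_p)$ is a $t$-invariant Lagrangian. Taking $\delta$-primary parts, the image $L$ of $V(W)$ in $V(Y)^r$ is a Lagrangian.

A small element $(v_1,\dots,v_r)\in L$ lifts to a small $u\in V(W)$. For every $j$, the character $\alpha_{j,u}$ restricts to $\alpha_{j,v_i}$ on the $i$-th boundary component of $W_{n_j}$. By Lemma 4.2 and (4.3),
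$$\sum_{i=1}^r\rho(Y_{n_j},\alpha_{j,v_i})=\operatorname{sign}W_{n_j}.$$
Subtracting the same equation for $u=0$ gives $\sum_if(v_i)=0$. ∎

The next lemma uses an idea of [LN1]: modulo integers, Casson–Gordon signatures detect self-linking.

**Lemma 4.4.** *For small $v\in V(Y)$, if $f(v)=0$ then $\lambda(v,\ell v)=0$.*

*Proof.* Fix $j$, and put $n=n_j$, $\chi=\chi_{j,v}$ and $w=p^{-j}v$. Let $\beta$ be the Bockstein of $\mathbb Z_p\to\mathbb Q_p\to\mathbb Q_p/\mathbb Z_p$, and put
$$s=\langle\chi\cup\beta\chi,[Y_n]\rangle\in\mathbb Q_p/\mathbb Z_p.$$
We first show that
$$f(v)_j\equiv\pm2s\pmod{\mathbb Z}.\tag{4.4}$$
Let $c$ be the order of $\chi$. By (4.3), both sides are additive bordism invariants of $(Y_n,\chi,\epsilon)$ in $\Omega_3(B(\mathbb Z/c\times\mathbb Z))\cong\mathbb Z/c$. This group is generated by the lens space $L(c,1)$, with its standard character and $\epsilon=0$. There the rho invariant is $\pm(1-2/c)$ and $s=\pm1/c$. This proves (4.4).

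Next we show that
$$s\equiv\pm\lambda(w,(t^n-1)w)\pmod{\mathbb Z_p}.\tag{4.5}$$
Write $Y_n=Y'\cup(F\times[0,1])$, where $Y'$ is the part of $Y_\infty$ between $F$ and $t^nF$. Use a cell structure in which $F$ has one vertex and $F\times[0,1]$ is a product. Represent $w|_{Y'}$ by a cellular cocycle. Extend it over the one remaining edge to a $\mathbb Q_p$-cochain that vanishes on a cycle representing $\mu_n$.

The coboundary of this cochain is supported on the cells $a\times[0,1]$, for $a$ an edge of $F$. On such a cell its value is $\pm((t^n-1)w)(a)\in\mathbb Z_p$. So the cochain represents $\chi$ modulo $\mathbb Z_p$, and $\beta\chi$ is, up to sign, the Gysin image of $(t^n-1)w|_F$. Taking the cup product with $\chi$ gives (4.5).

Now suppose that $f(v)=0$. By (4.4) and (4.5),
$$2\lambda\big(v,\,p^{-j}(t^{n_j}-1)v\big)\in p^j\mathbb Z_p\quad\text{for every }j.$$
Let $j\to\infty$ and apply (4.2). ∎

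### 4.2. Conclusion

Suppose that $K$ has finite order in the topological concordance group. By Lemma 4.3, $[X_K]$ has finite order in $\mathcal W$. Obtain a reduced form $X$ from $X_K$ by successive reductions. Each reduction changes the length by an even number, so $X$ has odd length. The property in Lemma 4.4 passes to reductions, so it holds for $X$.

The decoration vanishes on $P=P(X)$. Hence $\lambda(v,\ell v)=0$ for small $v\in P$, and by scaling for all $v\in P$. The bilinear form $\lambda(u,\ell v)$ is symmetric, so it vanishes on $P\times P$. Since $\ell P=P$, we get $P\subset P^\perp$. Thus $P$ is reducing, and $P=0$.

So $X$ is the sum of its atoms, and Theorem 2.4(b) gives $X\cong-X$. This contradicts Lemma 4.1. Hence $K$ has infinite order.

Finally, the algebraic concordance group has elements of order four [Le]. A splitting of Levine's homomorphism would represent one by a knot of finite order. This proves Theorem B. ∎

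## References

[AK] S. Akbulut and R. Kirby, *Branched covers of surfaces in 4-manifolds*, Math. Ann. 252 (1980).

[APS] M. Atiyah, V. Patodi and I. Singer, *Spectral asymmetry and Riemannian geometry II*, Math. Proc. Cambridge Philos. Soc. 78 (1975).

[CG] A. Casson and C. Gordon, *Cobordism of classical knots*, in À la recherche de la topologie perdue, Birkhäuser, 1986.

[Ch] W. Chen, *A note on 0-bipolar knots of concordance order two*, arXiv:1712.09622.

[DHST] I. Dai, J. Hom, M. Stoffregen and L. Truong, *More concordance homomorphisms from knot Floer homology*, Geom. Topol. 25 (2021).

[FQ] M. Freedman and F. Quinn, *Topology of 4-manifolds*, Princeton University Press, 1990.

[Fr] S. Friedl, *Eta invariants as sliceness obstructions and their relation to Casson–Gordon invariants*, Algebr. Geom. Topol. 4 (2004).

[Ha] D. K. Harrison, *A Grothendieck ring of higher degree forms*, J. Algebra 35 (1975).

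[He] M. Hedden, *Knot Floer homology of Whitehead doubles*, Geom. Topol. 11 (2007).

[HKL] M. Hedden, S.-G. Kim and C. Livingston, *Topologically slice knots of smooth concordance order two*, J. Differential Geom. 102 (2016); arXiv:1212.6628.

[HLR] M. Hedden, C. Livingston and D. Ruberman, *Topologically slice knots with nontrivial Alexander polynomial*, Adv. Math. 231 (2012).

[Ho] J. Hom, *An infinite-rank summand of topologically slice knots*, Geom. Topol. 19 (2015).

[HW] J. Hom and Z. Wu, *Four-ball genus bounds and a refinement of the Ozsváth–Szabó tau invariant*, J. Symplectic Geom. 14 (2016).

[Le] J. Levine, *Invariants of knot cobordism*, Invent. Math. 8 (1969).

[LN1] C. Livingston and S. Naik, *Obstructing four-torsion in the classical knot concordance group*, J. Differential Geom. 51 (1999).

[LN2] C. Livingston and S. Naik, *Knot concordance and torsion*, Asian J. Math. 5 (2001).

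[LN3] C. Livingston and S. Naik, *Stabilizing four-torsion in classical knot concordance*, arXiv:0908.0005.

[Mi] J. Milnor, *Infinite cyclic coverings*, in Conference on the Topology of Manifolds, Prindle, Weber & Schmidt, 1968.

[NW] Y. Ni and Z. Wu, *Cosmetic surgeries on knots in $S^3$*, J. Reine Angew. Math. 706 (2015).

[OS] P. Ozsváth and Z. Szabó, *Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary*, Adv. Math. 173 (2003).

[OSS] P. Ozsváth, A. Stipsicz and Z. Szabó, *Concordance homomorphisms from knot Floer homology*, Adv. Math. 315 (2017).

[Ra] J. Rasmussen, *Lens space surgeries and a conjecture of Goda and Teragaito*, Geom. Topol. 8 (2004).
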